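\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Zh}{\widehat{\Z}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\pr}{{\rm pr}}
\def\QED{\hfill $\Box$\medskip}

\begin{document}

\title{Affine modular curves and relations between modular units}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An affine complex curve is modular if it is dominated by $Y(N)$ for some $N$. We prove that only finitely many hyperbolic curves of genus $0$ are modular, and that, up to translation, only finitely many curves of given degree in $\Gm^2$ are parametrized by modular units. We also describe the parametrizations. Up to $\GL_2^+(\Q)$, constants and fourth roots, all relations of given degree between two independent modular units arise by evaluating finitely many theta function identities at torsion points. In particular, the solutions of $u+v=1$ in modular units form finitely many families. No condition is imposed on the level or on the field of definition.
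\end{abstract}

\maketitle

\section{Introduction}

Let $Y(N)=\Gamma(N)\backslash\HH$ be the complex modular curve of level $N$ and let $X(N)$ be its compactification. We study the curves that are dominated by some member of this tower.

Baker, Gonz\'alez-Jim\'enez, Gonz\'alez and Poonen \cite{BGGP} conjectured that, for each $g\ge2$, only finitely many projective curves of genus $g$ over $\Q$ are dominated by some $X_1(N)$, and they proved it for new curves. Gonz\'alez-Jim\'enez and Oyono \cite{GO} computed $44$ new plane quartics and showed by examples how differently the non-new case behaves. The question makes sense for every hyperbolic curve, and the first one is $\PP^1\setminus\{0,1,\infty\}$. A morphism from $Y(N)$ to this curve is a solution of
$$u+v=1$$
in \emph{modular units}, that is, in invertible regular functions on some $Y(N)$. More generally, by the Manin--Drinfeld theorem every curve with at least three punctures dominated by $Y(N)$ carries two units that are multiplicatively independent modulo constants. It therefore gives a polynomial relation between modular units.

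For each fixed $N$ the unit equation has finitely many non-constant solutions (cf. \cite[\S2]{BrK4}). Kubert and Lang \cite{KL} obtained solutions from division values of the $\wp$-function, and Brunault \cite{BrK4} used such solutions to construct elements of $K_4$. Brunault \cite{Br} also proved that only finitely many elliptic curves over $\Q$ are parametrized by modular units on $Y_1(N)$, with $N$ the conductor. The arguments of \cite{BGGP} and \cite{Br} rely on newforms, and curves of genus $0$ have no newform attached to them.

Our purpose is to treat all levels at once. Put $e(z)=\exp(2\pi iz)$, $q^s=e(s\tau)$ and
$$\theta(\tau,w)=q^{1/12}e(-w/2)\prod_{n\ge0}(1-q^ne(w))\prod_{n\ge1}(1-q^ne(-w)).$$
For $t=(t',t'')\in\Q^2$ let $\theta_t(\tau,w)=q^{t'^2/2}e(t'w)\,\theta(\tau,w+t'\tau+t'')$. A \emph{theta quotient} is a meromorphic function on $\HH\times\C^r$, $r\ge 0$, of the form
\begin{equation}\label{tq}
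\Theta(\tau,w)=c\prod_i\theta_{t_i}(\tau,L_i(w))^{m_i},\qquad \sum_i m_iL_i^2=0.
\end{equation}
Here $c\in\C^*$, $m_i\in\Z$, the $L_i$ are integral linear forms, and no factor is identically zero. Its \emph{specializations} are the functions $\Theta(\tau,x\tau+y)$, for those $x,y\in\Q^r$ at which no factor vanishes identically in $\tau$. They are modular units.

\begin{theorem}\label{main}
For every $d\ge1$ there is a finite set $\mathcal F_d$ of pairs $(\Theta_1,\Theta_2)$ of algebraically dependent theta quotients with the following property. Let $u_1,u_2$ be modular units of any level which are multiplicatively independent modulo constants and satisfy a polynomial equation of degree at most $d$. Then there are $\gamma\in\GL_2^+(\Q)$, $(\Theta_1,\Theta_2)\in\mathcal F_d$, $c_1,c_2\in\C^*$ and $x,y\in\Q^r$ such that
$$u_j(\gamma\tau)^4=c_j\,\Theta_j(\tau,x\tau+y),\qquad j=1,2.$$
\end{theorem}

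\begin{corollary}\label{cor}
\begin{itemize}
\item[(i)] Up to translation, only finitely many irreducible curves of degree at most $d$ in $\Gm^2$ are parametrized by modular units.
\item[(ii)] Up to isomorphism, only finitely many complex curves $\PP^1\setminus\Sigma$ with $3\le|\Sigma|<\infty$ are dominated by some $Y(N)$.
\item[(iii)] There are finitely many meromorphic functions $\Phi(\tau,w)$, with $\Phi^4$ and $(1-\Phi)^4$ theta quotients, whose non-constant specializations are, up to $\GL_2^+(\Q)$, exactly the non-constant $u$ such that $u$ and $1-u$ are modular units.
\end{itemize}
\end{corollary}

Part (ii) is the genus $0$ analogue of the conjecture of \cite{BGGP}, over $\C$ and with no newness hypothesis.

\begin{example}{\rm
Write $[ij]=\theta(\tau,w_i+w_j)\theta(\tau,w_i-w_j)$. Weierstrass's identity
$$[12][34]+[14][23]=[13][24]$$
gives a function $\Phi=[12][34]/([13][24])$ of the kind that occurs in (iii). Its specializations are cross-ratios of division values of $\wp$. Thus finitely many identities of this sort account for all solutions of the unit equation.}
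\end{example}

The paper is arranged as follows. Section \ref{units} collects the background on Siegel functions. In Section \ref{centre} we use hyperbolicity to bound the divisors of $u_1$ and $u_2$ in mean square, after a suitable substitution $\gamma$. In Section \ref{small} we show that the fourth power of a unit with such a divisor is a product of boundedly many Siegel functions. Section \ref{families} assembles these products into families and proves the results above.

{\it Remark:} The result of Section \ref{small} is an analogue of Loxton's theorem on cyclotomic integers \cite{Lox}, and it is related to Mersmann's finiteness theorem for eta quotients (see \cite{Bha}). The plan of combining a theorem of Loxton type with an argument on torsion points goes back to Dvornicich and Zannier \cite{DZ}.

{\it Notation:} We write $\doteq$ for equality up to a non-zero constant factor, and \emph{independent} means multiplicatively independent modulo constants. The letter $p$ denotes a prime. Let $\calP\subset\Zh^2$ be the set of column vectors that are non-zero modulo every prime. Both $\calP$ and $\PP^1(\Zh)=\calP/\Zh^*$ carry their $\GL_2(\Zh)$-invariant probability measures. Let $u$ be a modular unit of level $N$ and let $\gamma\in\SL_2(\Z)$ have first column $\ell$. We denote by $D_u(\ell)$ the leading exponent of $q$ in $u\circ\gamma$. It depends only on $\ell$ modulo $N$, so it defines a function on $\calP$, which determines $u$ up to a constant.

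\section{Modular units}\label{units}

Our reference for this section is \cite[Ch.~2]{KL}. For $a=(x,y)\in(\Q/\Z)^2$, $a\neq0$, the Siegel function $g_a=q^{x^2/2}\theta(\tau,x\tau+y)$ is well defined up to a constant. We put $g_0=\eta^2$. If $B(s)=\pi^{-2}\,{\rm Re}\sum_{m\ge1}e(ms)/m^2$ is the second periodic Bernoulli function, then
$$g_a\doteq q^{B(x)/2}E_aE_{-a},\qquad E_a=\prod_{n\equiv x\ (1),\ n>0}(1-q^ne(y)).$$
For $a\ne0$ the function $g_a$ is a modular unit, and $g_a\circ\gamma\doteq g_{a\gamma}$ for $\gamma\in\SL_2(\Z)$. Hence
\begin{equation}\label{divg}
D_{g_a}(\ell)=\tfrac12B(a\ell).
\end{equation}
Every modular unit has a positive power which is a constant times a product of functions $g_a^{\pm1}$, $a\neq 0$. We need this power to be uniform. That is due to Kubert and Lang \cite[Ch.~4]{KL} and Kubert \cite{Ku}, and we include a proof.

\begin{lemma}\label{square}
For every modular unit $u$ we have $u^2\doteq\prod_{a\ne0}g_a^{\varphi(a)}$, with $\varphi$ integer valued and finitely supported.
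\end{lemma}

{\bf Proof.} For some $N$ we can write $u\doteq q^\alpha R(m)$, where
$$R(m)=\prod_{n>0,\,y}(1-q^ne(y))^{m(n,y)}$$
and $m:\frac1N\Z\times\frac1N\Z/\Z\to\Q$ is periodic in $n$ and equal to $m^-(n,y):=m(-n,-y)$. The coefficients of $R(m)$ lie in $\Q(\zeta_N)$ and have bounded denominators \cite[Theorem 3.52]{Sh}. A power of $R(m)$ has integral coefficients, so by Gauss's lemma $R(m)$ does too.

Let $p\mid N$, fix $y$, and let $\mu:\frac1N\Z\to\Q$ be periodic. Subtract $\mu(n)$ from $m(n,y+j/p)$ for all $n$ and all $j$ modulo $p$, and add $\mu(n)$ to $m(pn,py)$. This move changes neither $R(m)$ nor $R(m^-)$. In each coset of $\frac1p\Z/\Z$ in the $p$-part of $\frac1N\Z/\Z$, mark one element of maximal order. The numbers $e(y)$ such that $y$ has no marked component form a $\Z$-basis of $\Z[\zeta_N]$. Treating the $y$ by decreasing order, and each order prime by prime, our moves make $m$ supported on these $y$.

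The coefficient of $q^n$ in the product of the factors of $R(m)$ of index $\ge n$ is $-\sum_ym(n,y)e(y)$. By induction $m(n,y)\in\Z$ for $n>0$, and by periodicity for all $n$. If the positive integer $M$ is a period, then
$$\prod_{n\equiv x\ (M),\ n>0}(1-q^ne(y))=\prod_{My'=y}E_{(x/M,y')}.$$
So $R(m)=\prod E_a^{\varphi(a)}$ and $R(m^-)=\prod E_{-a}^{\varphi(a)}$ for an integer valued $\varphi$. Therefore $u^2\doteq q^{\alpha'}\eta^{2\varphi(0)}\prod_{a\neq0}g_a^{\varphi(a)}$. Now $q^{\alpha'}\eta^{2\varphi(0)}$ is a modular unit, which forces $\alpha'=\varphi(0)=0$. \QED

\section{Parametrizations of hyperbolic curves}\label{centre}

\begin{proposition}\label{L2}
Let $u_1,u_2$ be independent modular units satisfying an equation of degree at most $d$. There is $\gamma\in\GL_2^+(\Q)$ such that $\|D_{u_j\circ\gamma}\|_{L^2(\calP)}\le C(d)$ for $j=1,2$.
\end{proposition}

The proof rests on three lemmas about functions on $\PP^1(\Zh)$.

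\subsection{Greatest common divisors}
For $x,y\in\PP^1(\Zh)$, represented by vectors of $\calP$, put $\langle x,y\rangle_p=|\det(x,y)|_p^{-1}\in[1,\infty]$. Let $(x,y;m)$ be the largest divisor of $m$ modulo which $x$ and $y$ agree.

\begin{definition}
A pair $(f,h)$ of non-negative functions on $\PP^1(\Zh)$ is admissible if, for some $N$, both factor through $\PP^1(\Z/N\Z)$ and $f(x)h(y)\le(x,y;N)^2$ for all $x,y$.
\end{definition}

Any multiple of $N$ serves equally well. Similar conditions for sets of integers are studied in \cite{KM,GW}. For a finite set $S$ of primes, $f_S$ denotes the integral of $f$ over the components outside $S$.

\begin{lemma}\label{marg}
If $(f,h)$ is admissible, then $f_S(x)h_S(y)\le\prod_{p\in S}\langle x,y\rangle_p^2$ for all $S,x,y$. In particular $\int f\int h\le1$.
\end{lemma}

{\bf Proof.} We integrate out one prime at a time. So it suffices to show that $\int f\int h\le1$ when $f,h\geq 0$ are non-zero locally constant functions on $\PP^1(\Z_p)$ with $f(x)h(y)\le\langle x,y\rangle_p^2$.

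View $\PP^1(\Z_p)$ as the boundary of the Bruhat--Tits tree, with edges of length $1$. Let $b_x$ be the Busemann function that vanishes at the standard vertex and decreases towards $x$. For a point $o$ of the tree put $f_o(x)=f(x)p^{b_x(o)}$, and define $h_o$ likewise. If $o$ lies on the geodesic from $x$ to $y$, then $p^{b_x(o)+b_y(o)}=\langle x,y\rangle_p^{-2}$, so $f_o(x)h_o(y)\le1$.

The product $\max f_o\cdot\max h_o$ tends to infinity with $o$. Choose $o$ minimizing it. If all points where $f_o$ or $h_o$ is maximal lay in a single direction from $o$, a small step in that direction would decrease both maxima. So $o$ lies on a geodesic joining a maximum of $f_o$ to a maximum of $h_o$, and $\max f_o\cdot\max h_o\le1$. Finally, $\int p^{-b_x(o)}dx$ equals $1$ at vertices and is convex on edges. Thus $\int f\le\max f_o$ and $\int h\le\max h_o$. \QED

The next statement is a weighted form of the spread lemma of Alweiss, Lovett, Wu and Zhang \cite{ALWZ}. The second moment step in its proof is taken from Mossel, Niles-Weed, Sun and Zadik \cite{MNSZ}.

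\begin{lemma}\label{spread}
Let $\calQ$ be a finite set of integers $\ge2$, let $\Omega_Q$ $(Q\in\calQ)$ be finite sets, and let $\mu_1,\mu_2$ be probability measures on $\prod\Omega_Q$. Suppose that, for every $I\subset\calQ$, prescribing the coordinates in $I$ defines a set of measure at most $K\prod_{Q\in I}Q^{-1/8}$ for both. Then there are $x\in{\rm supp}\,\mu_1$ and $y\in{\rm supp}\,\mu_2$ with $\prod_{x_Q=y_Q}Q\le C(K)$.
\end{lemma}

{\bf Proof.} Regard points of $\prod\Omega_Q$ as subsets of $\Omega=\coprod\Omega_Q$. Give the elements of $\Omega_Q$ weight $\log Q$, and let $w(S)$ be the total weight of $S$. If $S$ is contained in a point, then $|S|!\le e^{w(S)}$. Hence $w(S)\le2^j$ implies $|S|\le c2^j/j$ for $j\geq 1$, with $c$ absolute. Put
$$\delta_j=j^{-2},\qquad \eta_j=K(2/\delta_j)^{c2^j/j}\exp(-2^{j-4}).$$
Choose $j_0=j_0(K)$ with $\sum_{j>j_0}\delta_j\le\frac12$ and $\sum_{j>j_0}2\sqrt{\eta_j}\le\frac13$.

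Let $W$ be a uniformly random subset of $\Omega$. We claim that, with probability at least $\frac23$, some $x\in{\rm supp}\,\mu_1$ has $w(x\setminus W)\le2^{j_0}$. The same then holds for $\mu_2$ and $\Omega\setminus W$. When both events occur, $w(x\cap y)\le2^{j_0+1}$, which proves the lemma.

Take $J>j_0$ so large that all points have weight at most $2^J$. Let $W_J,\dots,W_{j_0+1}$ be independent random sets, where $W_j$ contains each element independently with probability $\delta_j$. We may assume that their union lies in $W$. Starting from $\rho_J=\mu_1$, we define measures $\rho_j$ on sets of weight at most $2^j$. Call $S\in{\rm supp}\,\rho_j$ \emph{good} if there is $S'\in{\rm supp}\,\rho_j$ with $S'\subset S\cup W_j$ and $w(S\cap S')\le2^{j-1}$. To form $\rho_{j-1}$, move the mass of each good $S$ to one such $S\cap S'$ and discard the rest.

Sets only shrink in this process, so $\rho_j\{S:S\supset T\}\le Ke^{-w(T)/8}$ for all $T$. Also $S'\subset(S\cap S')\cup W_j$. Hence the union of $W$ with any set in the support of $\rho_j$ contains a point of ${\rm supp}\,\mu_1$. It remains to show that step $j$ discards an expected mass of at most $2\sqrt{\eta_j}$.

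Fix $\rho_j$ and put $Z(Y)=\sum_{S'\subset Y}\rho_j(S')\delta_j^{-|S'|}$. Give the pairs $(S,W_j)$ the product measure. The image of this measure under $(S,W_j)\mapsto S\cup W_j$ has density $Z$ with respect to the law of $W_j$. So the pairs with $Z(S\cup W_j)\le\sqrt{\eta_j}$ have measure at most $\sqrt{\eta_j}$. If $S$ is not good, then $Z(S\cup W_j)$ equals its partial sum $Z^*$ over those $S'$ with $w(S\cap S')>2^{j-1}$. For each $S$,
$$\EE Z^*=\sum_{w(S\cap S')>2^{j-1}}\rho_j(S')\,\delta_j^{-|S\cap S'|}\le K(2/\delta_j)^{|S|}\exp(-2^{j-4})\le\eta_j.$$
So the pairs with $Z^*>\sqrt{\eta_j}$ also have measure at most $\sqrt{\eta_j}$. \QED

\begin{lemma}\label{bounded}
Let $(f,h)$ be admissible with $\int f\geq\kappa$ and $\int h\ge\kappa$, where $\kappa>0$. Suppose that no residue class modulo a prime carries more than half of $\int h$. Then $\|f\|_2,\|h\|_2\le C(\kappa)$.
\end{lemma}

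{\bf Proof.} All constants depend only on $\kappa$, and $\kappa\le1$ by Lemma \ref{marg}. Let $\nu_f,\nu_h$ be the probability measures proportional to $f\,dx$ and $h\,dx$. For every $S$,
\begin{equation}\label{quarter}
\nu_f\{f_S<\kappa/4\}\le\tfrac14,\qquad\nu_h\{h_S<\kappa/4\}\le\tfrac14.
\end{equation}

{\it Step 1: one prime.} Given $x$, the hypothesis and (\ref{quarter}) provide $y$ with $\langle x,y\rangle_p=1$ and $h_{\{p\}}(y)\ge\kappa/4$. By Lemma \ref{marg}, $f_{\{p\}}\le4/\kappa$. So a class modulo $p^k$ has $\nu_f$-measure at most $\frac12$ as soon as $p^k\ge8/\kappa^2$. Given $y$, we can therefore find $x$ with $\langle x,y\rangle_p<8/\kappa^2$ and $f_{\{p\}}(x)\ge\kappa/4$. Thus $h_{\{p\}}\ll1$ as well. From now on $f$ and $h$ play symmetric roles.

{\it Step 2: residue classes.} By Step 1, $\int\log\langle x,y\rangle_p\,d\nu_h(y)\ll(\log p)/p$ for every $x$. Moreover $\sum_{p\mid m}(\log p)/p\ll\log(2\log3m)$. By Markov's inequality there is $A$ such that, with $\Lambda(m)=(2\log3m)^A$,
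\begin{equation}\label{markov}
\nu_h\Big\{y:\prod_{p\mid m}\langle x,y\rangle_p>\Lambda(m)\Big\}\le\tfrac14\qquad\mbox{for all $x$ and $m$.}
\end{equation}
Let $S$ be the set of primes dividing $m$. By (\ref{quarter}), (\ref{markov}) and Lemma \ref{marg}, $f_S\ll\Lambda(m)^2$. A class modulo $m$ has Haar measure at most $1/m$. So there is $K\geq1$ such that every class modulo $m$ has measure at most $Km^{-1/2}$ for $\nu_f$, and likewise for $\nu_h$.

{\it Step 3: large values.} Suppose that $\delta=\nu_f\{f>T\}$ is positive, and let $\mu$ be $\nu_f$ conditioned on $\{f>T\}$. Take $m$ maximal such that some class $X$ modulo $m$ has $\mu(X)\ge m^{-1/4}$. By Step 2 such an $m$ exists and $m\le(K/\delta)^4$. We may assume $m\mid N$.

Let $\mu_1$ be $\mu$ conditioned on $X$. By maximality, each class modulo $mn$ has $\mu_1$-measure at most $n^{-1/4}$. Let $\mu_2$ be $\nu_h$ conditioned on the set of $y$ with $h(y)\ge\kappa/4$ and $(x,y;m)\le\Lambda(m)$ for $x\in X$. This set has measure at least $\frac12$.

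Let $\calQ$ consist of the numbers $Q=p^{2^j}$, $j\geq0$, with $mQ\mid N$. Attach to $x$ the coordinates $x_Q=x\bmod p^{v_p(m)}Q$. The least common multiple of $I\subset\calQ$ is at least $\prod_{Q\in I}Q^{1/2}$. So the images of $\mu_1,\mu_2$ satisfy the hypothesis of Lemma \ref{spread} with constant $2K$. We obtain $x\in X$ and $y$ with $f(x)>T$, $h(y)\ge\kappa/4$ and
$$(x,y;N)\le(x,y;m)\prod_{x_Q=y_Q}Q^2\ll\Lambda(m).$$
Admissibility gives $T\ll\Lambda(m)^2\ll(\log(3K/\delta))^{2A}$. Hence $\delta\ll\exp(-cT^{1/(2A)})$ for some $c>0$, and $\int f\,d\nu_f\ll1$. As $\int f\le1/\kappa$, we conclude that $\int f^2\ll1$. \QED

\subsection{Horoballs}\mbox{}\medskip

{\bf Proof of Proposition \ref{L2}.} Let $U$ be the normalization of the curve in $\Gm^2$ parametrized by $(u_1,u_2)$, and let $\overline U$ be its smooth completion. Let $F:X(N)\to\overline U$ be the induced map, with $N\ge3$. The punctures $P\in\overline U\setminus U$ are the zeros and poles of the two coordinates. There are at most $4d$ of them, and by independence at least three. So $U$ is hyperbolic.

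For a puncture $P$, put $D_P(\ell)=n/N$ if the cusp $\ell$ maps to $P$ with ramification index $n$, and $D_P(\ell)=0$ otherwise. Then $|D_{u_j}|\le d\sum_PD_P$. Let $I$ be the index of the image of $\Gamma(N)$ in ${\rm PSL}_2(\Z)$. Abramovich \cite{Ab} proved that every non-constant function on $X(N)$ has degree at least $7I/800$. Since $\deg u_1\le d\deg F$,
\begin{equation}\label{mass}
\int D_P=\frac{\deg F}{I}\ge\kappa:=\frac7{800d}.
\end{equation}

Let $\gamma\in\SL_2(\Z)$ have first column $\ell$, with $D_P(\ell)=n/N>0$. Uniformize $U$ by $\HH$ so that $P$ is at $\infty$, with stabilizer generated by $z\mapsto z+1$. Then $F\circ\gamma$ has a lift $\widetilde F:\HH\to\HH$ with $\widetilde F(\tau+N)=\widetilde F(\tau)+n$. As a function of $q^{1/N}$, $e(\widetilde F)$ maps the unit disc to itself and vanishes to order $n$ at $0$. By Schwarz's lemma, ${\rm Im}\,\widetilde F(\tau)\ge D_P(\ell)\,{\rm Im}\,\tau$. So $F$ maps the horoball $\{D_P(\ell)\,{\rm Im}(\gamma^{-1}\tau)>1\}$ into the neighbourhood $\{{\rm Im}\,z>1\}$ of $P$. By Shimizu's lemma, these neighbourhoods are disjoint for distinct punctures. Hence so are the horoballs, which means that
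\begin{equation}\label{ford}
D_P(\ell)D_{P'}(\ell')\le\det(\ell,\ell')^2
\end{equation}
for $P\ne P'$ and primitive $\ell,\ell'\in\Z^2$.

Now let $\ell,\ell'\in\calP$ and $k=\gcd(\det(\ell,\ell'),N)$. Choose $\varepsilon\in(\Z/N\Z)^*$ with $\det(\ell,\ell')\equiv\varepsilon k$, and $\sigma\in{\rm Aut}(\C)$ with $\sigma\zeta_N=\zeta_N^\varepsilon$. Applying $\sigma$ to $q$-expansions gives a parametrization of $U^\sigma$ of level $N$. By the Galois action on modular functions \cite[\S6.2]{Sh}, its functions are $D_{\sigma P}(\ell_1,\ell_2)=D_P(\ell_1,\varepsilon\ell_2)$.

The vectors $(\ell_1,\varepsilon^{-1}\ell_2)$ and $(\ell'_1,\varepsilon^{-1}\ell'_2)$ modulo $N$ lift to primitive integral vectors of determinant exactly $k$. Indeed, after acting by $\SL_2(\Z)$ they are $(1,0)$ and $(\alpha,k)$, and $\gcd(\alpha,k)=1$ because $k\mid N$. So (\ref{ford}) for $U^\sigma$ gives $D_P(\ell)D_{P'}(\ell')\le k^2$. Define $f_P(x)$ as the maximum of $D_P(\ell)$ over all $\ell\in\calP$ above $x\in\PP^1(\Zh)$. We have shown that $(f_P,f_{P'})$ is admissible for $P\ne P'$.

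Finally, let $\gamma$ be an integral matrix of positive determinant. Replacing $u_j$ by $u_j\circ\gamma$ replaces $D_P(\ell)$ by $D_P(\ell')m^2/\det\gamma$, where $\gamma\ell=m\ell'$ with $\ell'$ primitive. The factor $m^2/\det\gamma$ is the Jacobian of $\gamma$ on $\PP^1(\Zh)$. So the measure $f_P\,dx$ is replaced by its pullback under $\gamma$.

Fix a puncture $P_0$. For each $p$, project $f_{P_0}dx$ to the boundary of the tree at $p$. This measure has no atoms. Walking in a direction of more than half the mass for as long as one exists, we reach a vertex with no such direction. For $p\nmid N$ the standard vertex will do. These vertices come from a single lattice $\gamma\Z^2\subset\Q^2$. After the substitution $\gamma$, no residue class modulo a prime carries more than half of $\int f_{P_0}$. Admissibility and (\ref{mass}) hold for the new parametrization too. So Lemma \ref{bounded} applies to $(f_P,f_{P_0})$ for every $P\neq P_0$, and it bounds all $\|D_P\|_2$ in terms of $d$. \QED

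\section{Modular units with small divisors}\label{small}

\begin{proposition}\label{sparse}
For every $M$ there is $K$ such that, if $u$ is a modular unit with $\|D_u\|_2\le M$, then $u^4$ is a constant times a product of at most $K$ factors $g_a^{\pm1}$ with $a\ne0$.
\end{proposition}

The difficulty is that the $g_a$ satisfy distribution relations, which link different levels. We shall choose among the resulting expressions for $u^4$ at random.

Let $A_n$ be the set of elements of exact order $n$ in $(\Q/\Z)^2$, so that $A_n=\prod_{p^k\|n}A_{p^k}$. Functions on $A_n$ are given the $\ell^2$ norm. A \emph{fibre} of $A_{p^k}$ is a fibre of multiplication by $p$ on this set. It has $p^2$ elements if $k\ge2$ and $p^2-1$ if $k=1$. A \emph{$p$-fibre} of $A_n$ is a fibre in the $p$-component, the other components being fixed.

Let $\Pi_p$ be the operator that subtracts from a function on $A_{p^k}$ its mean on each fibre. In each fibre $F$ choose a point $b_F$, uniformly and independently, and put $(s_px)(b)=x(b)-x(b_F)$ for $b\in F$. Then
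$$s_p\Pi_p=s_p,\qquad\Pi_ps_p=\Pi_p,\qquad\EE s_p=\Pi_p.$$
On $A_n$ let $\Pi=\bigotimes\Pi_p$ and $s^{(n)}=\bigotimes s_p$, with independent choices for all $p$ and $n$. If $x$ is integer valued, then $s^{(n)}x-x$ is an integral combination of indicator functions of $p$-fibres, $p\mid n$. We first treat a single level.

\begin{lemma}\label{lift}
There is an absolute constant $c_0>0$ such that $\Pi x=0$ or $\|\Pi x\|\ge c_0$ for every $n$ and every $x:A_n\to\Z$. If $\|\Pi x\|\le M$ and $0<\epsilon\le\frac12$, then $\|s^{(n)}x\|\le C(M,\epsilon)$ with probability at least $1-\epsilon$.
\end{lemma}

{\bf Proof of Lemma \ref{lift}.} Let $z$ be a non-constant function on a fibre with $m$ points, with values in a lattice of minimum $c$. Then
$$\|\Pi_pz\|^2=\frac1m\sum_{\{b,b'\}}|z(b)-z(b')|^2\ge\Big(1-\frac1m\Big)c^2.$$
By induction on the primes we may take $c_0^2=\prod_p(1-1/(p^2-1))$.

Put $L=16M^2/c_0^2$ and choose $p_0$ with $\sum_{p>p_0}L/(p^2-1)\le\epsilon$. Apply the $s_p$ to $\Pi x$ in decreasing order of $p$. Suppose that on reaching $p>p_0$ the current vector $y$ has norm at most $2M$. As a function of the $p$-component, $y=\Pi_pz$, where $z$ has values in a lattice of minimum at least $c_0$. At most $L$ points $b$ have $|y(b)|\ge c_0/2$. On the remaining points of each fibre $z$ is constant. Subtracting these constants, we may assume that $z$ is supported on at most $L$ points. By Cauchy--Schwarz,
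$$\|y\|^2\ge\Big(1-\frac L{p^2-1}\Big)\|z\|^2.$$
With probability at least $1-L/(p^2-1)$ no $b_F$ lies in the support of $z$, and then $s_py=z$. So with probability at least $1-\epsilon$ the squared norm stays at most $M^2/(1-\epsilon)\le2M^2$ through all $p>p_0$. Each remaining $s_p$ multiplies the norm by at most $2p$. \QED

{\bf Proof of Proposition \ref{sparse}.} For a finitely supported $\varphi$ on $(\Q/\Z)^2$ put
$$\widehat\varphi(\ell)=\sum_a\varphi(a)e(a\ell),\qquad\beta(\varphi)(\ell)=\sum_{m\ge1}\frac{\widehat\varphi(m\ell)}{m^2}\qquad(\ell\in\calP).$$
By (\ref{divg}), the unit $\prod_{a\ne0} g_a^{\varphi(a)}$ has divisor function ${\rm Re}\,\beta(\varphi)/(2\pi^2)$ when $\varphi$ is integer valued and $\varphi(0)=0$. By Lemma \ref{square} and $g_a\doteq g_{-a}$, we can write $u^4\doteq\prod g_a^{\varphi(a)}$ with $\varphi$ integer valued and even, and $\varphi(0)=0$. Then $\beta(\varphi)=8\pi^2D_u$. It suffices to find an integer valued $\varphi'$ with $\beta(\varphi')=\beta(\varphi)$, $\varphi'(0)=0$ and $\|\varphi'\|$ bounded in terms of $M$.

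{\it Step 1: decomposition by level.} Let $\pr_n$ be the orthogonal projection of $L^2(\calP)$ on the functions modulo $n$ that are orthogonal to all functions modulo proper divisors of $n$. Let $x$ be a function on $A_n$. Extended by zero, $\Pi x$ has sum zero on each coset of the $p$-torsion, for $p\mid n$. So its Fourier transform vanishes at vectors that are not primitive modulo $n$. Also, on $\calP$ the transform of a $p$-fibre is a function modulo $n/p$. By Parseval's identity,
\begin{equation}\label{pars}
\pr_n\widehat x=\widehat{\Pi x},\qquad\|\widehat{\Pi x}\|_2\ge\|\Pi x\|.
\end{equation}

We now compute $\pr_{n'}\beta(x)$, which vanishes unless $n'\mid n$. Let $p^k\|n$, $p^{k'}\|n'$ and $p^j\|m$, and consider the $p$-factor of $e(ma\ell)$ for $a\in A_n$. If $k'\ge1$, only $j=k-k'$ contributes. If $k'=0$, this factor is replaced by its mean, which is $0$ for $j<k-1$, $-1/(p^2-1)$ for $j=k-1$, and $1$ for $j\ge k$. In this case $p^j$ acts on the surviving components through $\sigma_p^j$, where $\sigma_p$ is multiplication by $p$ on $A_{n'}$. The sum over $j$, with weights $p^{-2j}$, is $(1-p^{-2}\sigma_p)^{-1}$ if $k=0$. If $k\geq1$ it is
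$$(1-p^{-2}\sigma_p)^{-1}\,\frac{\sigma_p^{k-1}(\sigma_p-1)}{p^{2(k-1)}(p^2-1)}.$$
Hence $\pr_{n'}\beta(x)$ is the Fourier transform of $\prod_{p\nmid n'}(1-p^{-2}\sigma_p)^{-1}C_{n,n'}x$, where
$$C_{n,n'}=V_{n,n'}\circ\bigotimes_{p\mid n}T_p$$
and the operators are as follows.
\begin{itemize}
\item If $k'\ge1$ and $j=k-k'$, then $T_p=p^{-2j}\Pi_p\circ[p^j]_*$. Here $[p^j]_*$ sums over the fibres of multiplication by $p^j$.
\item If $k'=0$, then $T_p$ is the sum of all values, divided by $p^{2(k-1)}(p^2-1)$.
\item $V_{n,n'}$ is the product of a permutation, given by multiplying components by units, and of the operators $\sigma_p-1$ for $p\mid n$, $p\nmid n'$.
\end{itemize}
In particular $C_{n,n}=\Pi$. Put $\psi_{n'}=\sum_{n'\mid n}C_{n,n'}(\varphi|_{A_n})$. By (\ref{pars}), the $\psi_{n'}$ depend only on $\beta(\varphi)$, and
\begin{equation}\label{psi}
\sum_{n'}\|\psi_{n'}\|^2\le\zeta(2)^2\|\beta(\varphi)\|_2^2\ll M^2.
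\end{equation}

{\it Step 2: a random representative.} The indicator functions of $\{b:pb=a\}$ and of $\{a\}$ have the same $\beta$. So a $p$-fibre of $A_n$ has the same $\beta$ as an integer valued function on $A_{n/p}$, and this function is zero if $n=p$.

Let $N$ annihilate the support of $\varphi$, and run through the divisors $n$ of $N$ in decreasing order. At stage $n$, replace the current restriction $x_n$ to $A_n$ by $s^{(n)}x_n$. Correct the restrictions to the $A_{n/p}$ by integer valued functions so that $\beta$ is unchanged. The result is an integer valued $\varphi'$ with $\beta(\varphi')=\beta(\varphi)$ and $\varphi'(0)=0$.

Put $\lambda_n=\Pi x_n$. It depends only on the choices made before stage $n$, and $\varphi'|_{A_n}=s^{(n)}\lambda_n$. Computing $\psi_{n'}$ from $\varphi'$ gives
\begin{equation}\label{rec}
\lambda_{n'}=\psi_{n'}-\sum_{n'\mid n,\ n\ne n'}C_{n,n'}s^{(n)}\lambda_n.
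\end{equation}

{\it Step 3: the second moment.} The sum of $s_px$ over a fibre $F$ is $-|F|(\Pi_px)(b_F)$. These sums are independent and have mean zero, and their variances add up to at most $p^2\|x\|^2$. So $\EE\,T_ps_p=0$ whenever $k'<k$, and
$$\EE\|T_ps_px\|^2\le\left\{\begin{array}{ll}
\|x\|^2&\mbox{if }k'=k,\\
p^{2-4(k-k')}\|x\|^2&\mbox{if }1\le k'<k,\\
2p^{-2}\|x\|^2&\mbox{if }k'=0.
\end{array}\right.$$
These bounds hold for vector valued $x$, so by independence they multiply over $p$. The terms of the sum in (\ref{rec}) are martingale differences. Therefore
\begin{equation}\label{var}
\EE\|\lambda_{n'}\|^2=\|\psi_{n'}\|^2+\sum_{n'\mid n,\ n\ne n'}\EE\|C_{n,n'}s^{(n)}\lambda_n\|^2.
\end{equation}

Since $\zeta(2)<\frac74$, we can fix $\epsilon_p\in(0,1]$, equal to $1$ for all large $p$, with $\zeta(2)\prod_p(1+8\epsilon_pp^{-2})\le\frac74$. The weights $\omega(n)=\prod_{p\nmid n}\epsilon_p$ lie between a positive absolute constant and $1$. We have $\sum_{j\ge1}p^{2-4j}\le1/(p^2-1)$ and $\|\sigma_p-1\|^2\le4$. So for fixed $\lambda$,
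\begin{align*}
\sum_{n'\mid n,\ n'\ne n}\frac{\omega(n')}{\omega(n)}\,\EE\|C_{n,n'}s^{(n)}\lambda\|^2
&\le\Big(\prod_{p\mid n}\Big(1+\frac1{p^2-1}+\frac{8\epsilon_p}{p^2}\Big)-1\Big)\|\lambda\|^2\\
&\le\tfrac34\|\lambda\|^2.
\end{align*}
Multiplying (\ref{var}) by $\omega(n')$ and summing gives $\sum\omega(n)\EE\|\lambda_n\|^2\le4\sum\|\psi_n\|^2$. By (\ref{psi}), there is $M_1\geq1$ depending only on $M$ such that $\sum\|\lambda_n\|^2\le M_1^2$ with probability at least $\frac34$.

{\it Step 4: conclusion.} In that event, by Lemma \ref{lift}, at most $k_1=\lceil M_1^2/c_0^2\rceil$ of the $\lambda_n$ are non-zero. Apply the second part of Lemma \ref{lift} with $\epsilon=1/(4k_1)$, conditionally on the past, at the first $k_1$ stages with $0<\|\lambda_n\|\le M_1$. With probability at least $\frac12$ we obtain $\|\varphi'\|^2\le k_1C(M_1,\epsilon)^2$. Since $\sum|\varphi'(a)|\le\|\varphi'\|^2$, the proposition follows. \QED

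\section{Families of parametrizations}\label{families}

Put $G=(\Q/\Z)^2$, with $\SL_2(\Z)$ acting on the right. A sequence $z^{(k)}\in G^r$ is \emph{generic} if the order of $\chi(z^{(k)})\in G$ tends to infinity for every non-zero integral linear form $\chi$ in $r$ variables.

\begin{lemma}\label{dense}
If $z^{(k)}$ is generic and $M\ge1$, then $\bigcup_kz^{(k)}\Gamma(M)$ is dense in $((\R/\Z)^2)^r$.
\end{lemma}

{\bf Proof.} The value of a non-trivial character at $z^{(k)}\gamma$ is $e(b_1\ell_1+b_2\ell_2)$. Here $\ell_1,\ell_2$ are the columns of $\gamma$, and $b_i=\chi_i(z^{(k)})$ with $(\chi_1,\chi_2)\ne(0,0)$. By symmetry assume $\chi_2\ne0$. Average over the closure of $\Gamma(M)$ in $\SL_2(\Zh)$. This group is invariant under $\ell_2\mapsto\ell_2+M\ell_1$, so the absolute value of the average is at most the probability that $Mb_2\ell_1=0$. If $Mb_2$ has order $n$, this condition fixes the class of $\ell_1$ in $\PP^1(\Z/n\Z)$, so its probability is $O_M(1/n)$. This tends to $0$, and Weyl's criterion applies. \QED

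{\bf Proof of Theorem \ref{main}.} By Propositions \ref{L2} and \ref{sparse}, after a substitution $\gamma$ we have
\begin{equation}\label{prod}
u_j^4\doteq\prod_{i=1}^Kg_{a_i}^{m_{ij}},\qquad j=1,2,
\end{equation}
with $K$ bounded in terms of $d$, all $a_i\neq0$, and $m_{ij}\in\{0,\pm1\}$. There are finitely many possibilities for $K$ and $(m_{ij})$, and we fix one. Let $\mathcal S\subset(G\setminus\{0\})^K$ be the set of $(a_i)$ for which the two products in (\ref{prod}) are independent and satisfy an equation of degree at most $4d$. This set contains the tuples that we must describe, and it is stable under $\SL_2(\Z)$.

By a \emph{coset} we mean a set $t+L(G^r)$, with $t\in G^K$ and $L=(L_i)$ a tuple of integral linear forms. We claim that $\mathcal S$ is covered by finitely many cosets, each containing points $t+L(z^{(k)})\in\mathcal S$ with $z^{(k)}$ generic. Suppose that a coset has no such sequence. Then there are finitely many primitive forms $\chi$ and elements $b\in G$ such that every $z$ with $t+L(z)\in\mathcal S$ satisfies one of the equations $\chi(z)=b$. Each equation defines a coset with $r-1$ parameters. The claim follows by induction, starting from $G^K$.

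Fix one of these cosets, lift the $t_i$ to $\Q^2$, and put
$$\Theta_j=\prod_i\theta_{t_i}(\tau,L_i(w))^{m_{ij}},\qquad Q_j=\tfrac12\sum_im_{ij}L_i^2.$$
No factor vanishes identically, since the coset meets $\mathcal S$. For $z=(x,y)\in\R^r\times\R^r$ with all $t_i+L_i(z)\notin\Z^2$, let
$$U_{j,z}(\tau)=q^{Q_j(x)}\Theta_j(\tau,x\tau+y).$$
For rational $z$ we have $U_{j,z}\doteq\prod_ig_{t_i+L_i(z)}^{m_{ij}}$. It remains to prove that $Q_1=Q_2=0$ and that $\Theta_1,\Theta_2$ are algebraically dependent.

Choose $M$ with $Mt=0$ in $G^K$, so that $\Gamma(M)$ fixes $t$. By Lemma \ref{dense}, the rational $z$ with $t+L(z)\in\mathcal S$ are dense in $\R^{2r}$. For these $z$, the Wronskian in $\tau$ of the monomials $U_{1,z}^{\alpha_1}U_{2,z}^{\alpha_2}$ of degree at most $4d$ vanishes. By continuity it vanishes wherever it is defined. Take $y=0$, and take $x$ with coordinates algebraically independent over $\Q$. We get a non-trivial relation
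\begin{equation}\label{rel}
\sum_\alpha c_\alpha\,q^{\alpha_1Q_1(x)+\alpha_2Q_2(x)}\,(\Theta_1^{\alpha_1}\Theta_2^{\alpha_2})(\tau,x\tau)=0.
\end{equation}

When $L_i\ne0$, the number $L_i(x)$ is irrational. So near $w=x\tau$ the product defining $\Theta_1^{\alpha_1}\Theta_2^{\alpha_2}$ expands as an absolutely convergent series in monomials $q^se(\lambda\cdot w)$, with $s\in\Q$ and $\lambda\in\Q^r$. Only finitely many of them have $s+\lambda\cdot x$ below any given bound. For a rational quadratic form $Q$, the number $Q(x)+\lambda\cdot x+s$ determines $(Q,\lambda,s)$. Comparing coefficients in (\ref{rel}), we find that for each $Q$
\begin{equation}\label{split}
\sum_{\alpha_1Q_1+\alpha_2Q_2=Q}c_\alpha\Theta_1^{\alpha_1}\Theta_2^{\alpha_2}=0
\end{equation}
identically in $(\tau,w)$. One of these relations is non-trivial, so $\Theta_1$ and $\Theta_2$ are algebraically dependent.

Suppose that $(Q_1,Q_2)\ne(0,0)$. The non-trivial relation (\ref{split}) has at least two terms, and its exponents lie on a line whose direction $(n_1,n_2)\in\Z^2\setminus\{0\}$ satisfies $n_1Q_1+n_2Q_2=0$. So $\Theta_1^{n_1}\Theta_2^{n_2}$ is constant. Then $U_{1,z}^{n_1}U_{2,z}^{n_2}$ is constant for every $z$, contrary to the definition of $\mathcal S$. \QED

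{\bf Proof of Corollary \ref{cor}.} (i) Dependent units parametrize translates of subtori, and there are finitely many subtori of degree at most $d$. Otherwise Theorem \ref{main} applies. The Zariski closure of the image of $(\Theta_1,\Theta_2)$ is an irreducible curve $W$, and $(u_1^4,u_2^4)$ parametrizes a translate of $W$. So $(u_1,u_2)$ parametrizes a translate of one of the finitely many components of the preimage of $W$ under the fourth power map.

(ii) We may assume $\{0,1,\infty\}\subset\Sigma$. Let $u:Y(N)\to\PP^1\setminus\Sigma$ be non-constant and let $t$ be another point of $\Sigma$. The modular units $u$ and $(u-1)(u-t)$ parametrize the conic $Y=(X-1)(X-t)$. The translation class of this conic determines $\{t,1/t\}$. By (i), $t$ lies in a fixed finite set.

(iii) Let $W_0$ be the image of the line $X+Y=1$ under the fourth power map. No non-trivial translation of $\Gm^2$ preserves the line, so it maps birationally to $W_0$. Thus $X=\rho(X^4,Y^4)$ on the line, for some rational function $\rho$. Since $W_0$ is not a translate of a subtorus, its stabilizer is finite. So for each pair in $\mathcal F_1$ that occurs, only finitely many $(c_1,c_2)$ make $(c_1\Theta_1,c_2\Theta_2)$ land in $W_0$.

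For these put $\Phi=\rho(c_1\Theta_1,c_2\Theta_2)$. Then $\Phi^4=c_1\Theta_1$ and $(1-\Phi)^4=c_2\Theta_2$. By Theorem \ref{main}, applied to $(u,1-u)$, every non-constant solution is a specialization of some $\Phi$ up to $\GL_2^+(\Q)$. Conversely, a non-constant specialization $u$ of $\Phi$ is a rational function of the modular units $u^4$ and $(1-u)^4$. Hence $u$ and $1-u$ are modular units. \QED

\section{Conclusion}

For curves parametrized by modular units, bounding the degree leaves finitely many curves up to translation and finitely many families of parametrizations, across the whole modular tower. In genus $0$ this answers the affine form of the finiteness question of \cite{BGGP,GO}.

We have not computed the lists, and our constants are too large for a search. The method needs punctures, so it does not address the projective conjecture of \cite{BGGP}. It is also limited to curves. Relations with four or more terms, such as
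$$u(\tau)+v(\tau)=u(n\tau)+v(n\tau)\qquad(u+v=1),$$
involve two unrelated lattices, while Proposition \ref{L2} produces only one. This leaves the following question:

\emph{Do all linear relations with a given number of terms between modular units come from finitely many theta identities, when several variables $\tau_1,\dots,\tau_s$ are allowed?}

\end{document}
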